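\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bQG}{\mathbf{Q}_{G}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\lo}{\mathrm{lg}}
\newcommand{\Had}{H_{\mathrm{ad}}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\ef}[2]{\{#1,#2\}}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
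\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\begin{document}

\title{\Large\bf A mirror formula for the equivariant quantum $K$-theory\\
of flag manifolds of arbitrary type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for every simple algebraic group $G$, the torus-equivariant
$K$-theoretic $J$-function of $G/B$ is the trace of a product of
$q$-exponentials in a quantum torus. The arguments of these exponentials
quantize the terms of the Givental--Rietsch superpotential, and the
loop-rotation parameter becomes the quantization parameter. When $G$ is not
simply-laced, the quantum torus belongs to the unfolded Dynkin diagram, and the
trace is twisted by the diagram automorphism. We deduce a fermionic recursion
in all types, finite $q$-hypergeometric formulas for the $J$-functions of all
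partial flag manifolds, and a positivity theorem. The proof combines a rigidity
property in the equivariant parameters with the cyclic rotation of words under
the twisted trace.
\end{abstract}

\section{Introduction.}

Let $G$ be a simply-connected simple algebraic group over $\BC$, with maximal
torus $H$, Borel subgroup $B$, and simple roots $\alpha_i$,
$i\in I=\{1,\dots,n\}$. The Chevalley formula of Naito, Orr, and Sagaki
\cite{NOS}, extended to arbitrary weights in \cite{LNS}, describes the action of
line bundles on the equivariant $K$-group of the semi-infinite flag manifold
$\bQG$. It is a system of difference equations for the graded characters of
level-zero Demazure submodules. When the loop-rotation parameter $q$ is set to
$1$, it describes, by Kato's theorem \cite{Ka}, the quantum $K$-ring
$QK_H(G/B)$.

These structures are governed by one series, the $K$-theoretic $J$-function
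\[
J(q,z;Q)=\sum_{d\in Q^{\vee,+}}J_d(q,z)\,Q^d,\qquad z\in H,
\]
of Givental and Lee \cite{GL} (see \S\ref{subsec:J}). It determines the ring
$QK_H(G/B)$ by \cite{IMT}. The graded characters of line bundles on $\bQG$ are
obtained from it by localization \cite{BF2}, and those for the semi-infinite
Schubert varieties then follow by applying Demazure operators
\cite[\S6.1]{NOS}. Our aim is to compute $J$ in closed form, by mirror symmetry.

In quantum cohomology, the $J$-function is a period $\oint e^{\mathcal W}$ of a
superpotential
\[
\mathcal W=\sum_{i\in I}x_i+\sum_{i\in I}Q_iy_i
\]
on a unipotent cell of the Langlands dual group. This is due to Givental
\cite{Gi2} in type $A$ and to Rietsch \cite{R1,R2} in general; see \cite{LT,Ch}
for partial flag manifolds. To our knowledge, $K$-theoretic formulas of this
kind for $G/B$ have been confined to type $A$, where Gelfand--Tsetlin patterns
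and quiver presentations are available (see \cite{GLO}, and \cite{GY} for
Grassmannians). Givental and Lee conjectured that $J$ is the Whittaker function
of a quantum group \cite{Et,Se}. Braverman and Finkelberg \cite{BF1} proved this
for simply-laced $G$. For other $G$ the conjecture fails: the Whittaker function
computes the characters of different spaces, the twisted zastava \cite{BF3}.

We obtain a formula in all types by quantizing the unfolded group. Let
$\ti I\supset I$ be the simply-laced Dynkin diagram, with automorphism $\sigma$,
whose $\sigma$-fixed Lie algebra is Langlands dual to that of $G$. A reduced
word for the longest element of the Weyl group determines a quantum torus $\BT$
attached to $\ti I$, on which $\sigma$ acts. It contains quantizations
$x_i$, $y_i$ of the terms of $\mathcal W$, and a monomial $D_\mu$ for each
coweight $\mu$. It also carries a functional $\tr$ such that $\tr(1)=1$ and
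$\tr(uu')=\tr(u'\sigma(u))$; for simply-laced $G$, this is the constant term.
The definitions are in Section~\ref{sec:torus}. Write
\[
(q)_k=(1-q)\cdots(1-q^k),\qquad (q)_d=\prod_{i\in I}(q)_{d_i},\qquad
E(x)=\sum_{k\ge0}\frac{x^k}{(q)_k},
\]
where $d=\sum_id_i\alpha_i^\vee$.

\begin{ithm}[Mirror formula]\label{ithm1}
Let $G$ be of arbitrary type. For every dominant coweight $\mu$,
\begin{equation}\label{eq:mirror}
J(q,q^\mu;Q)=
\frac{\tr\bigl(D_\mu^{-1}\,E(x_1)\cdots E(x_n)\,E(Q_1y_1)\cdots E(Q_ny_n)\bigr)}
{\tr\bigl(D_\mu^{-1}\,E(x_1)\cdots E(x_n)\bigr)} .
\end{equation}
The denominator is a power of $q$ times
$\prod_{\alpha\in\Delta^+}1/(q)_{\pair{\alpha}{\mu}}$.
\end{ithm}

The points $q^\mu$ are Zariski dense, so \eqref{eq:mirror} determines $J$.
In fact, it expresses each $J_d(q,z)$ as a finite $q$-hypergeometric sum
(Theorem~\ref{thm:main}). As $q\to1$, the right-hand side degenerates to the
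period of $\mathcal W$ (Remark~\ref{rem:classical}).

To state the second result, let $m\in\{1,2,3\}$ be the order of $\sigma$. Split
$I=I_\sh\sqcup I_\lo$ into short and long simple roots, regarding all roots as
short if $G$ is simply-laced, and put $z_i=z^{\alpha_i}$. Set
\[
p_\sh(d)=\sum_{i\in I_\sh}d_i^2-\sum_{\{i,j\}\not\subset I_\lo}d_id_j,\qquad
p_\lo(d)=\sum_{i\in I_\lo}d_i^2-\sum_{\{i,j\}\subset I_\lo}d_id_j,
\]
where $\{i,j\}$ runs over the unordered pairs of adjacent nodes. For
$\bullet\in\{\sh,\lo\}$, define operators on power series in the $Q_i$ by
\[
E_\bullet=\prod_{i\in I_\bullet}E(Q_i),\qquad
\Gamma_\bullet(z)\,Q^d=q^{p_\bullet(d)}
\Bigl(\prod_{i\in I_\bullet}z_i^{d_i}\Bigr)Q^d,
\]
and set
\begin{equation}\label{eq:G}
\CG(z)=E_\lo\,\bigl(E_\sh\Gamma_\sh(z)\bigr)^m\,\Gamma_\lo(z).
\end{equation}

\begin{ithm}[Fermionic recursion]\label{ithm2}
The series $J$ is the unique solution of $\CG(z)J=J$ with constant term $1$.
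\end{ithm}

For simply-laced $G$, this is the recursion of \cite{FFJMM}, proved for $J$ in
\cite{BF1} by a study of the singularities of zastava spaces. Operators of the
shape \eqref{eq:G} occur as time evolutions of quantum $Q$-systems, and Di
Francesco and Kedem \cite{DK} related them to $q$-Whittaker functions in the
classical types. Our proof is uniform and uses neither of these results.

The elements $x_i$ and $y_i$ have nonnegative coefficients. The case $\mu=0$ of
Theorem~\ref{ithm1} therefore gives the following.

\begin{icor}\label{icor3}
For all $G$ and $d$,
\[
(q)_d^2\,J_d(q,1)=\tr\bigl(x_1^{d_1}\cdots x_n^{d_n}\,y_1^{d_1}\cdots y_n^{d_n}\bigr)
\in\BZ_{\ge0}[q].
\]
\end{icor}

For the Whittaker functions of quantum groups, these numerators were studied by
Labelle \cite{La}, who found a positive formula in type $A$.

We also obtain a finite formula for every partial flag manifold $G/P_S$,
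$S\subset I$. Let $W_S$, $\Delta_S^+$, and $Q_S^{\vee,+}$ refer to the Levi
subgroup, and let $J^S$ be the $J$-function of $G/P_S$. The passage from $G/B$
to $G/P_S$ follows the method of \cite{ACT}.

\begin{icor}\label{icor4}
Let $\bar d$ be an effective degree for $G/P_S$, and let $d$ be its Peterson
lift, so that $\pair{\alpha}{d}\in\{0,-1\}$ for $\alpha\in\Delta_S^+$. With
$F_e$ the finite sum \eqref{eq:F},
\[
J^S_{\bar d}(q,z)=\sum_{w\in W_S}\ \sum_{e\in Q_S^{\vee,+},\ e\le d}
w\left(\frac{F_{d-e}(q,z)\,F_e(q^{-1},z)}{\prod_{\alpha\in\Delta_S^+}(1-z^\alpha)}\right).
\]
\end{icor}

This formula uses the mirror of $G/B$. We do not prove a version of
\eqref{eq:mirror} on Rietsch's smaller mirror of $G/P_S$.

Here is the idea of the proof. We regard $J_d$ as a rational function of $z$.
Its residues are proportional to coefficients of lower degree, as in Givental's
fixed-point recursion \cite{Gi1}. We show that the constants of proportionality
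need not be computed: they are forced by those for the simple roots. On the
mirror side, the evaluation of the trace on monomials locates the poles, and
moving a word $m$ times around the twisted trace gives the equation
\eqref{eq:G} for the right-hand side of \eqref{eq:mirror}. This equation then
yields the required proportionality.

Section~\ref{sec:torus} constructs the quantum torus, and
Section~\ref{sec:main} states the main result for general $z$.
Section~\ref{sec:rigid} contains the rigidity property. Its hypotheses are
verified for $J$ in Section~\ref{sec:prf1} and for the mirror in
Section~\ref{sec:prf2}. The proofs are completed in Section~\ref{sec:prf3}.
Appendix~\ref{sec:ex} works out an example in type $B_2$.

\section{Quantum tori and twisted traces.}\label{sec:torus}

\subsection{Root data and unfolding.}

Let $\Delta\supset\Delta^+$ be the roots and positive roots of $G$, and $W$ the
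Weyl group. Let $P$ and $P^\vee$ be the weight and coweight lattices, and
$Q^{\vee,+}=\sum_i\BZ_{\ge0}\alpha_i^\vee$. We write $e\le d$ if
$d-e\in Q^{\vee,+}$. The adjoint torus $\Had$ has character lattice $\BZ\Delta$;
for $\mu\in P^\vee$, the point $q^\mu\in\Had$ is given by
$(q^\mu)^\alpha=q^{\pair{\alpha}{\mu}}$.

All identities to be proved are rational in $q$, degree by degree. We may
therefore take $q$ to be a transcendental complex number with $0<|q|<1$. We set
$(x;q)_\infty=\prod_{j\ge0}(1-q^jx)$ and
$(x;q)_k=(x;q)_\infty/(q^kx;q)_\infty$ for $k\in\BZ$. Thus $1/(q)_k=0$ for
$k<0$.

There is a simply-laced Cartan matrix $(c_{ab})_{a,b\in\ti I}$ of finite type,
with an automorphism $\sigma$ and an identification $a\mapsto\bar a$ of the set
of $\sigma$-orbits with $I$, such that no two nodes of an orbit are adjacent and
\begin{equation}\label{eq:fold}
\pair{\alpha_i}{\alpha_{\bar b}^\vee}=\sum_{\bar a=i}c_{ab}.
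\end{equation}
For simply-laced $G$ we take $\ti I=I$ and $\sigma=1$. For $G$ of type $B_n$,
$C_n$, $F_4$, $G_2$, the diagram $\ti I$ has type $A_{2n-1}$, $D_{n+1}$, $E_6$,
$D_4$, respectively. We choose one node in each orbit and so regard $I$ as a
subset of $\ti I$. The nodes in $I_\sh$ are fixed by $\sigma$, and those in
$I_\lo$ have orbits of size $m$.

Let $\beta_a$ and $\omega_a$ be the simple roots and fundamental weights of
$\ti I$, let $\ti Q$ be its root lattice, and let $(\beta_a,\beta_b)=c_{ab}$. We
embed $\BZ\Delta$ in $\ti Q$, and $W$ in the Weyl group of $\ti I$, by
\[
\alpha_i\mapsto\sum_{\bar a=i}\beta_a,\qquad s_i\mapsto\prod_{\bar a=i}\ti s_a .
\]
These embeddings are compatible. The second preserves the longest element and
takes reduced words to reduced words. Let $\gamma\mapsto\gamma^\flat$ be the
linear map on $\ti Q$ with $\beta_a^\flat=\beta_{\bar a}$; then
$\gamma^\flat-\gamma\in(\sigma-1)\ti Q$. Finally, define a bilinear form on
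$\ti Q$ by
\[
\ef{\beta_a}{\beta_b}=
\begin{cases}1&\text{if }a=b,\\ c_{ab}&\text{if }\bar a>\bar b,\\
0&\text{otherwise}.\end{cases}
\]
It is $\sigma$-invariant, and
$\ef{\gamma}{\gamma'}+\ef{\gamma'}{\gamma}=(\gamma,\gamma')$.

\subsection{The quantum torus.}

Fix a reduced word for the longest element of $W$. Replacing each letter by its
orbit gives a reduced word $(a_1,\dots,a_N)$ in $\ti I$, divided into
\emph{blocks}. Put $\gamma_k=\ti s_{a_N}\cdots\ti s_{a_{k+1}}\beta_{a_k}$. The
sum of the $\gamma_k$ over a block is a positive root of $G$, and this labels
the blocks bijectively by $\Delta^+$. For $\bp=(p_k)\in\BZ^N$, let $p_\alpha$ be
the sum of the $p_k$ over the block $\alpha$.

Let $\BT$ be the $\BQ(q)$-algebra generated by $t_1^{\pm1},\dots,t_N^{\pm1}$,
subject to
\begin{equation}\label{eq:torus}
t_lt_k=q^{\ef{\beta_{a_l}}{\beta_{a_k}}}\,t_kt_l\qquad(k<l).
\end{equation}
It has the basis $t^{\bp}=t_1^{p_1}\cdots t_N^{p_N}$, and it is $\ti Q$-graded
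by $|t_k|=\beta_{a_k}$. Generators in the same block commute. Hence $\sigma$
acts on $\BT$ by permuting the generators in each block, and
$\sigma(t^{\bp})=t^{\sigma\bp}$. For $a\in\ti I$ and a weight $\nu$ of $\ti I$,
set
\[
x_a=\sum_{a_k=a}t_k,\qquad
D(\nu)=t_1^{(\nu,\gamma_1)}\cdots t_N^{(\nu,\gamma_N)}.
\]
For $\mu\in P^\vee$, set $D_\mu=D(\nu_\mu)$, where
$\nu_\mu=\sum_{i\in I}\pair{\alpha_i}{\mu}\omega_i$. The exponents of $D_\mu$ in
the block $\alpha$ add up to $\pair{\alpha}{\mu}$.

\begin{lem}\label{lem:D}
For homogeneous $u\in\BT$, we have
$D(\nu)\,u=q^{(\nu,|u|)-\ef{|u|}{|D(\nu)|}}\,u\,D(\nu)$.
\end{lem}

\begin{proof}
We may take $u=t_k$. Put $\beta=\beta_{a_k}$, $p_l=(\nu,\gamma_l)$,
$\delta=|D(\nu)|$, and $A=\sum_{l>k}p_l\beta_{a_l}$. Then
$\nu-A=\ti s_{a_{k+1}}\cdots\ti s_{a_N}\nu$, so $p_k=(\nu-A,\beta)$. By
\eqref{eq:torus}, the exponent of $q$ is
\[
\ef{A}{\beta}-\ef{\beta}{\delta-A-p_k\beta}
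=(A,\beta)+p_k-\ef{\beta}{\delta}=(\nu,\beta)-\ef{\beta}{\delta}.\qedhere
\]
\end{proof}

Write
\[
\bE=E(x_1)\cdots E(x_n)=\sum_{\gamma\in\ti Q}\bE_\gamma ,
\]
where $\bE_\gamma\in\BT$ is homogeneous of degree $\gamma$. Only the
representatives $1,\dots,n$ of the orbits occur in this product.

\begin{lem}\label{lem:E}
We have $\bE=\prod_{k:\,a_k\in I}E(t_k)$, with the factors in increasing order
of $k$.
\end{lem}

\begin{proof}
The $q$-binomial theorem gives $E(u+u')=E(u)E(u')$ if $u'u=quu'$. Hence
$E(x_i)$ is the increasing product of the $E(t_k)$ with $a_k=i$. To sort the
whole product, we need only exchange $t_l$ and $t_k$ with $k<l$ and $a_l<a_k$.
These commute by \eqref{eq:torus}.
\end{proof}

\subsection{The quantized superpotential.}

Let $\CU\subset\BT$ be the subalgebra generated by the $x_a$, $a\in\ti I$. The
next proposition restates known properties of Feigin's homomorphism.

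\begin{prop}\label{prop:feigin}
Let $a\in\ti I$.
\begin{enumerate}
\item There is a linear map $\partial_a:\CU\to\CU$ such that
$\partial_ax_b=\delta_{ab}$ and, for homogeneous $u,u'$,
\[
\partial_a(uu')=u\,\partial_a(u')+q^{\ef{\beta_a}{|u'|}}\,\partial_a(u)\,u'.
\]
\item We have $D(\omega_a)\in\CU$, and the coefficients of
$\partial_aD(\omega_a)$ in the basis $t^{\bp}$ lie in $\BZ_{\ge0}[q^{\pm1}]$.
\end{enumerate}
\end{prop}

\begin{proof}
It suffices to prove this after adjoining $v=q^{1/2}$. For the product
$u\circ u'=v^{-\ef{|u|}{|u'|}}uu'$, the relations \eqref{eq:torus} become
$t_l\circ t_k=v^{c_{a_ka_l}}\,t_k\circ t_l$. Let $\mathbf f$ be Lusztig's
algebra for $\ti I$, with generators $\theta_a$ and skew derivations $r_a$
\cite[\S1.2]{Lu}. Normalize its bilinear form by $(1,1)=1$ and
$(u,u'\theta_a)=(r_au,u')$. Feigin's homomorphism
$\Phi:\mathbf f\to(\BT,\circ)$, $\theta_a\mapsto x_a$, has the following
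properties (see \cite{Jo,Be}).
\begin{itemize}
\item It is injective.
\item The coefficient of $t^{\bp}$ in $\Phi(u)$ is a power of $v$ times
$(u,\theta_{a_1}^{(p_1)}\cdots\theta_{a_N}^{(p_N)})$.
\item Let $\Delta_a\in\mathbf f$ be the extremal minor: $(\Delta_a,u)$ is the
matrix coefficient of $u$ from the lowest to the highest canonical basis vector
of the simple module of lowest weight $-\omega_a$. Then $\Phi(\Delta_a)$ is a
power of $v$ times $D(\omega_a)$.
\end{itemize}
The image of $\Phi$ is $\CU$. Transport $r_a$ to $\CU$ and put
$\partial_au=v^{-\ef{|u|-\beta_a}{\beta_a}}r_au$. The rule
$r_a(u\circ u')=u\circ r_au'+v^{(\beta_a,|u'|)}r_au\circ u'$ then becomes (1).
The coefficients in (2) are powers of $v$ times
$(\Delta_a,\theta_{a_1}^{(p_1)}\cdots\theta_{a_N}^{(p_N)}\theta_a)$. These lie
in $\BZ_{\ge0}[v^{\pm1}]$ by the positivity of the canonical basis in
simply-laced type \cite[Theorem~22.1.7]{Lu}.
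\end{proof}

\begin{dfn}
For $a\in\ti I$, set $y_a=D(\omega_a)^{-1}\,\partial_aD(\omega_a)\in\BT$.
\end{dfn}

Thus $|y_a|=-\beta_a$ and $\sigma(y_a)=y_{\sigma a}$, and $y_a$ has coefficients
in $\BZ_{\ge0}[q^{\pm1}]$. Let $[a\in I]$ be $1$ if $a\in I$ and $0$ otherwise.

\begin{lem}\label{lem:Ey}
For $a\in\ti I$ and $\gamma\in\ti Q$,
\[
\bE_\gamma\,y_a=q^{\ef{\beta_a}{\gamma}}\,y_a\,\bE_\gamma+[a\in I]\,\bE_{\gamma-\beta_a}.
\]
\end{lem}

\begin{proof}
Put $D=D(\omega_a)$, and let $u\in\CU$ have degree $\gamma$. By
Lemma~\ref{lem:D}, $Du=q^{c(\gamma)}uD$, where $c$ is linear and
$c(\beta_a)=1-\ef{\beta_a}{|D|}$. Applying $\partial_a$ and using
$\partial_aD=Dy_a$, we get
\[
D\,\partial_au+q^{\ef{\beta_a}{\gamma}}Dy_au
=q^{c(\gamma)}\bigl(uDy_a+q^{\ef{\beta_a}{|D|}}\partial_a(u)D\bigr)
=Duy_a+qD\,\partial_au .
\]
Hence
\begin{equation}\label{eq:inner}
uy_a-q^{\ef{\beta_a}{\gamma}}y_au=(1-q)\,\partial_au .
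\end{equation}
Now $(1-q)\partial_ax_a^k=(1-q^k)x_a^{k-1}$, and $\ef{\beta_i}{\beta_j}=0$ for
$i<j$ in $I$. Therefore
$(1-q)\partial_a\bE_\gamma=[a\in I]\,\bE_{\gamma-\beta_a}$, and the lemma
follows by taking $u=\bE_\gamma$.
\end{proof}

\subsection{The twisted trace.}

The lattice $(\sigma-1)\BZ^N$ consists of those $\bp$ for which $p_\alpha=0$ for
all $\alpha\in\Delta^+$.

\begin{lem}\label{lem:tr}
There is a unique linear map $\tr:\BT\to\BQ(q)$ which vanishes on $t^{\bp}$ for
$\bp\notin(\sigma-1)\BZ^N$ and satisfies
\[
\tr(1)=1,\qquad \tr(uu')=\tr(u'\sigma(u))\quad(u,u'\in\BT).
\]
For $\bp\in(\sigma-1)\BZ^N$, the value $\tr(t^{\bp})$ is a power of $q$ whose
exponent is an integral quadratic form in $\bp$.
\end{lem}

\begin{proof}
We must set $\tr(g^{-1}\sigma(g))=1$ for all monomials $g$. Suppose that
$g^{-1}\sigma(g)$ and $g'^{-1}\sigma(g')$ are proportional. Then $g'$ is
proportional to $hg$ for a $\sigma$-fixed monomial $h$, so the two elements are
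equal. Thus $\tr$ is well defined.

For any monomial $h$, the map $u\mapsto h^{-1}u\sigma(h)$ permutes the elements
$g^{-1}\sigma(g)$, and it permutes the lines spanned by the other monomials.
Hence it preserves $\tr$, which gives $\tr(hu')=\tr(u'\sigma(h))$. For the last
assertion, choose the exponent vector of $g$ linearly in $\bp$ and use
\eqref{eq:torus}.
\end{proof}

\begin{rem}\label{rem:classical}
At $q=1$, the $t_k$ are the coordinates of
$\exp(t_1e_{a_1})\cdots\exp(t_Ne_{a_N})$, and $y_a$ is the logarithmic derivative
of an extremal minor under right translation by $e_a$. The functional $\tr$
becomes the constant term on the $\sigma$-fixed subtorus, which is a Lusztig
chart for the Langlands dual group of $G$. On this chart,
$\sum_{i\in I}(x_i+Q_iy_i)$ is the superpotential of \cite{R1}. Rescale
$t_k\mapsto(1-q)t_k$ and $Q_i\mapsto(1-q)^2Q_i$, and let $q\to1$. Then the
product of $q$-exponentials in \eqref{eq:mirror} tends to $e^{\mathcal W}$.
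\end{rem}

\section{Main result.}\label{sec:main}

\subsection{The $J$-function.}\label{subsec:J}

Let $X=G/B$, with base point $o$. The cotangent space $T_o^*X$ has character
$\sum_{\alpha\in\Delta^+}z^\alpha$. For $0\ne d\in Q^{\vee,+}$, let $M_d$ be the
fiber over $o$ of the evaluation map
$\overline{\mathcal M}_{0,1}(X,d)\to X$. It is a smooth proper Deligne--Mumford
stack with an action of $\Had$. Let $L$ be the cotangent line at the marked
point. We set $J_0=1$ and
\[
J_d(q,z)=\frac1{1-q}\,\chi\Bigl(M_d,\frac1{1-qL}\Bigr).
\]
This power series in $q$ is a rational function of $q$ and $z\in\Had$. The
series $J=\sum_dJ_dQ^d$ is the restriction to $o$ of the $J$-function of
\cite{GL}. Its restrictions to the other fixed points are the series $w(J)$,
$w\in W$, where $w(z^\lambda)=z^{w\lambda}$. The series $J^S$ for $G/P_S$ is
defined in the same way.

\subsection{Statement of the main result.}

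For $\mu\in P^\vee$ and $u\in\BT$, set
$\langle u\rangle_\mu=\tr(D_\mu^{-1}\bE u)$. By Lemma~\ref{lem:E}, $\bE$ involves
exactly one generator from each block. So at most one monomial of $\bE$
contributes to $\langle t^{-\bp}\rangle_\mu$, and Lemma~\ref{lem:tr} gives
\begin{equation}\label{eq:mono}
\langle t^{-\bp}\rangle_\mu
=\frac{q^{f(\mu,\bp)}}{\prod_{\alpha\in\Delta^+}(q)_{\pair{\alpha}{\mu}+p_\alpha}},
\end{equation}
where $f$ is an integral quadratic form on $P^\vee\times\BZ^N$. Write
\[
f(\mu,\bp)=f(\mu,0)+f(0,\bp)+\pair{\kappa(\bp)}{\mu},
\]
with $\kappa:\BZ^N\to\BZ\Delta$ linear. Define a linear map $\phi$ from $\BT$ to
the rational functions on $\Had$ by
\begin{equation}\label{eq:phi}
\phi(t^{-\bp})=\frac{q^{f(0,\bp)}\,z^{\kappa(\bp)}}
{\prod_{\alpha\in\Delta^+}(qz^\alpha;q)_{p_\alpha}} .
\end{equation}
By \eqref{eq:mono}, for dominant $\mu$ we have
\begin{equation}\label{eq:spec}
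\phi(u)\big|_{z=q^\mu}=\langle u\rangle_\mu/\langle1\rangle_\mu .
\end{equation}
Finally, expand $y_1^{d_1}\cdots y_n^{d_n}=\sum_{\bp}c_{d,\bp}(q)\,t^{-\bp}$,
where $c_{d,\bp}(q)\in\BZ_{\ge0}[q^{\pm1}]$, and set
\begin{equation}\label{eq:F}
F_d(q,z)=\frac{\phi(y_1^{d_1}\cdots y_n^{d_n})}{(q)_d}
=\frac1{(q)_d}\sum_{\bp}
\frac{c_{d,\bp}(q)\,q^{f(0,\bp)}\,z^{\kappa(\bp)}}
{\prod_{\alpha\in\Delta^+}(qz^\alpha;q)_{p_\alpha}} .
\end{equation}

\begin{thm}\label{thm:main}
For every $d\in Q^{\vee,+}$, we have $J_d(q,z)=F_d(q,z)$.
\end{thm}

In particular, $F=\sum_dF_dQ^d$ does not depend on the reduced word, the
numbering of $I$, or the representatives of the orbits. We prove the theorem by
showing that $J$ and $F$ are both admissible in the sense of the next section.

\section{A rigidity property.}\label{sec:rigid}

For $\alpha\in\Delta^+$ and $r\ge1$, set
$Z_{\alpha,r}=\{z\in\Had\mid z^\alpha=q^{-r}\}$. Since roots are primitive in
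$\BZ\Delta$, these are distinct irreducible hypersurfaces. On $Z_{\alpha,r}$ we
have
\begin{equation}\label{eq:refl}
s_\alpha z=q^{r\alpha^\vee}z .
\end{equation}
The holomorphic function
\[
\Pi(z)=\prod_{\alpha\in\Delta^+}(qz^\alpha;q)_\infty
\]
has simple zeros along the $Z_{\alpha,r}$ and no other zeros. It does not vanish
identically on $s_\alpha Z_{\alpha,r}=\{z^\alpha=q^r\}$.

\begin{dfn}\label{dfn:adm}
Let $K=\sum_{d\in Q^{\vee,+}}K_d(z)Q^d$, where the $K_d$ are rational functions
on $\Had$ and $K_0=1$. Put $\ti K=\Pi K$. We call $K$ \emph{admissible} if the
following hold.
\begin{enumerate}
\item[(A)] Each $\ti K_d$ is holomorphic on $\Had$.
\item[(B)] For all $\alpha$ and $r$, as series of meromorphic functions on
$Z_{\alpha,r}$,
\[
\ti K(z)=\ti K_{r\alpha^\vee}(z)\,Q^{r\alpha^\vee}K(s_\alpha z).
\]
\item[(C)] For $i\in I$ and $r\ge1$, we have
$K_{r\alpha_i^\vee}=1/\bigl((q)_r(qz_i;q)_r\bigr)$.
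\item[(D)] For $d\ne0$ and every regular dominant $\xi\in P^\vee$, the function
$K_d(s^\xi)$ is bounded as $s\to0$ and tends to $0$ as $s\to\infty$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{lem:sym}
If $K$ is admissible, then $\ti K(z)=Q^{r\alpha^\vee}\ti K(s_\alpha z)$ on
$Z_{\alpha,r}$, for all $\alpha$ and $r$.
\end{lem}

\begin{proof}
By (B), on $Z_{\alpha,r}$ we have
\begin{equation}\label{eq:C}
\ti K(z)=C_{\alpha,r}(z)\,Q^{r\alpha^\vee}\ti K(s_\alpha z),\qquad
C_{\alpha,r}(z)=\frac{\ti K_{r\alpha^\vee}(z)}{\Pi(q^{r\alpha^\vee}z)} .
\end{equation}
Since $\Pi(z)/\Pi(q^{r\alpha^\vee}z)$ is rational, $C_{\alpha,r}$ is a rational
function on $Z_{\alpha,r}$. We must show that it equals $1$.

First let $\alpha=\alpha_i$. The product $\Pi'$ of the factors of $\Pi$ with
$\alpha\ne\alpha_i$ is $s_i$-invariant. By (C), at $z_i=q^{-r}$ we have
\[
\ti K_{r\alpha_i^\vee}(z)=\Pi'(z)\,\frac{(q;q)_\infty}{(q)_r}
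=\Pi'(z)\,(q^{r+1};q)_\infty=\Pi(s_iz).
\]
So $C_{\alpha_i,r}=1$.

For $\mu\in P^\vee$, consider the formal series $\Psi(\mu)=Q^\mu\ti K(q^\mu)$,
which is defined by (A). If $\pair{\alpha_i}{\mu}=-r<0$, then
$s_i\mu=\mu+r\alpha_i^\vee$, and the case just proved gives
$\Psi(\mu)=\Psi(s_i\mu)$. Hence $\Psi$ is $W$-invariant. It is nonzero for
dominant $\mu$, because then $\Pi(q^\mu)\ne0$. Thus it is nonzero for all $\mu$.

Now let $\alpha$ be arbitrary. Take $\mu$ with $\pair{\alpha}{\mu}=-r$ such that
$C_{\alpha,r}$ is regular at $q^\mu$. Then \eqref{eq:C} reads
$\Psi(\mu)=C_{\alpha,r}(q^\mu)\Psi(s_\alpha\mu)$, so $C_{\alpha,r}(q^\mu)=1$.
Since $q$ is not a root of unity, these points are Zariski dense in
$Z_{\alpha,r}$. Hence $C_{\alpha,r}=1$.
\end{proof}

\begin{prop}\label{prop:rigid}
There is at most one admissible series.
\end{prop}

\begin{proof}
Let $K$ and $K'$ be admissible, let $d\ne0$, and assume that $K_e=K'_e$ for all
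$e<d$. By Lemma~\ref{lem:sym}, $\ti K_d-\ti K'_d$ vanishes on every
$Z_{\alpha,r}$. Hence the rational function $K_d-K'_d$ has no poles, so it is a
Laurent polynomial. By (D), its restriction to each curve $s^\xi$ is a
polynomial in $s$ that tends to $0$ at infinity, and is therefore zero. Choosing
$\xi$ to separate its monomials, we obtain $K_d=K'_d$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: part 1.}\label{sec:prf1}

In this section we show that $J$ is admissible.

\subsection{Poles and residues.}

Consider the graph space $\overline{\mathcal M}_{0,0}(X\times\BP^1,(d,1))$, with
its action of $H\times\BC^*$. Each $\lambda\in P$ gives a line bundle on it,
pulled back from the Pl\"ucker embedding of the space of quasi-maps. The
localization formula of Givental and Lee \cite{GL} (see also \cite{BF1,ACT})
computes its equivariant Euler characteristic as
\begin{equation}\label{eq:graph}
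\begin{gathered}
\sum_{w\in W}\ \sum_{0\le e\le d}z^{w\lambda}q^{\pair{\lambda}{e}}A_{w,e},\\
A_{w,e}=w\left(\frac{J_e(q,z)\,J_{d-e}(q^{-1},z)}{R(z)}\right),\qquad
R(z)=\prod_{\alpha\in\Delta^+}(1-z^\alpha).
\end{gathered}
\end{equation}
Here $e$ and $d-e$ are the degrees of the trees attached over $0$ and $\infty$.
In particular, the sum in \eqref{eq:graph} is a regular function on $H$ for
every $\lambda\in P$.

\begin{lem}\label{lem:JAB}
The series $J$ satisfies {\rm(A)} and {\rm(B)}.
\end{lem}

\begin{proof}
Let $Z\subset H$ be an irreducible hypersurface, with local ring $\CR$. Let
$\tau_{w,e}:\CR[P]\to\CR$ be the $\CR$-algebra homomorphism sending the basis
element $[\lambda]$ to $z^{w\lambda}q^{\pair{\lambda}{e}}$. By \eqref{eq:graph},
\begin{equation}\label{eq:reg}
\sum_{w,e}\tau_{w,e}(g)\,A_{w,e}\in\CR\qquad\text{for all }g\in\CR[P].
\end{equation}
Call $(w,e)\ne(1,d)$ a \emph{partner} if $\tau_{w,e}$ and $\tau_{1,d}$ agree
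modulo the maximal ideal, that is, if
$z^{\lambda-w\lambda}=q^{\pair{\lambda}{e-d}}$ on $Z$ for all $\lambda$. For a
partner, $w\ne1$. Two independent characters cannot both be constant on $Z$, so
$1-w$ has rank one. Thus $w=s_\alpha$ for a root $\alpha\in\Delta^+$ determined
by $Z$. Take $\lambda_0\in P$ with $\pair{\lambda_0}{\alpha^\vee}=1$. We find
that
\[
z^\alpha=q^{-r}\text{ on }Z,\qquad e=d-r\alpha^\vee,
\]
for an integer $r\ge0$. In particular, there is at most one partner.

For each $(w,e)$ other than $(1,d)$ and the partner, choose $\lambda$ such that
$\tau_{1,d}[\lambda]-\tau_{w,e}[\lambda]$ is a unit. Let $g$ be the product of
the corresponding elements $[\lambda]-\tau_{w,e}[\lambda]$. Then $\tau_{1,d}(g)$
is a unit, and only $(1,d)$ and the partner contribute to \eqref{eq:reg} for
multiples of $g$.

If there is no partner, then $A_{1,d}=J_d/R$ lies in $\CR$. If there is a
partner $(s_\alpha,e)$, apply \eqref{eq:reg} to
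$g\cdot([\lambda_0]-\tau_{s_\alpha,e}[\lambda_0])$. This gives
$(1-q^rz^\alpha)A_{1,d}\in\CR$. Applying \eqref{eq:reg} to $g$ then gives
\begin{equation}\label{eq:cancel}
A_{1,d}+A_{s_\alpha,e}\in\CR .
\end{equation}
If $r=0$, the factor $1-z^\alpha$ divides $R$, so $J_d$ is regular along $Z$.
Hence $J_d$ has at most simple poles, and these lie on the $Z_{\alpha,r}$ with
$r\ge1$ and $r\alpha^\vee\le d$. This proves (A).

For (B), let $r\ge1$. If $r\alpha^\vee\not\le d$, then $\ti J_d$ vanishes on
$Z_{\alpha,r}$. Otherwise
\[
A_{s_\alpha,e}=J_{d-r\alpha^\vee}(q,s_\alpha z)\cdot
s_\alpha\bigl(J_{r\alpha^\vee}(q^{-1},z)/R(z)\bigr).
\]
The first factor is regular along $Z_{\alpha,r}$ by (A). The second does not
depend on $d$, and has at most a simple pole, by \eqref{eq:cancel} for
$d=r\alpha^\vee$. Multiply \eqref{eq:cancel} by $\Pi R$ and restrict to
$Z_{\alpha,r}$. We get $\ti J_d(z)=c(z)J_{d-r\alpha^\vee}(s_\alpha z)$ with $c$
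independent of $d$. The case $d=r\alpha^\vee$ shows that
$c=\ti J_{r\alpha^\vee}$.
\end{proof}

\subsection{Rank one and growth.}

\begin{lem}\label{lem:JCD}
The series $J$ satisfies {\rm(C)} and {\rm(D)}.
\end{lem}

\begin{proof}
A stable map of degree $r\alpha_i^\vee$ through $o$ lies in the fiber $\BP^1$ of
$G/B\to G/P_{\{i\}}$. So (C) is the formula of \cite{GL} for the $J$-function of
$\BP^1$.

For (D), apply localization to the action of $\BC^*$ on $M_d$ through $\xi$:
\[
(1-q)J_d(q,s^\xi)=\sum_Y\chi\Bigl(Y,\frac1{(1-qL)\,\lambda_{-1}(N_Y^*)}\Bigr),
\]
where $Y$ runs over the fixed components. A factor $(1-s^k\ell)^{-1}$ of nonzero
weight $k\in\BQ$ is bounded at $s=0$ and at $s=\infty$, and it tends to $0$ at
$s=\infty$ if $k>0$. It therefore suffices to show that, on each $Y$, either $L$
or $N_Y^*$ has a positive weight.

Take a fixed stable map. A finite cover of $\BC^*$ acts on its domain. All
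weights of $T_o^*X$ are positive. Hence, on a non-contracted component, the
cotangent line at a point mapping to $o$ has positive weight. If the marked
point lies on such a component, then $L$ has positive weight. Otherwise, since
$d\ne0$, there is a node joining a component contracted to $o$ with a
non-contracted component. The action on the contracted component is trivial, so
the smoothing of this node gives a positive weight of $N_Y^*$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: part 2.}\label{sec:prf2}

In this section we show that $F$ is admissible.

\subsection{The cyclic relation.}

\begin{prop}\label{prop:cyc}
There are $\eta_a\in\BZ\Delta$, $a\in\ti I$, with
$\sum_{\bar a=i}\eta_a=\alpha_i$, such that for every homogeneous $u\in\BT$,
\begin{equation}\label{eq:cyc}
\phi(y_au)=[a\in I]\,\phi(u)+z^{\eta_a}q^{\ef{\beta_a}{\beta^\flat}}\phi(u\,y_{\sigma a}),
\qquad\text{where }\beta=-|y_au| .
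\end{equation}
\end{prop}

\begin{proof}
Let $\mu$ be dominant, and put $D=D_\mu$ and $\delta=|D|$. The trace vanishes on
homogeneous elements of degree $\gamma$ unless $\gamma^\flat=0$. So the only
component of $\bE$ that contributes to $\langle y_au\rangle_\mu$ or to
$\langle uy_{\sigma a}\rangle_\mu$ is $\bE_\gamma$, with
$\gamma=(\delta+\beta)^\flat$. If $a\in I$, the only one that contributes to
$\langle u\rangle_\mu$ is $\bE_{\gamma-\beta_a}$. By Lemma~\ref{lem:Ey},
\[
\langle y_au\rangle_\mu=[a\in I]\,\langle u\rangle_\mu
+q^{\ef{\beta_a}{\gamma}}\tr(D^{-1}y_a\bE_\gamma u).
\]
By Lemma~\ref{lem:D},
$D^{-1}y_a=q^{(\nu_\mu,\beta_a)-\ef{\beta_a}{\delta}}\,y_aD^{-1}$. By
Lemma~\ref{lem:tr},
$\tr(y_aD^{-1}\bE_\gamma u)=\langle uy_{\sigma a}\rangle_\mu$. Define $\eta_a$ by
\[
\pair{\eta_a}{\mu}=(\nu_\mu,\beta_a)+\ef{\beta_a}{\delta^\flat-\delta};
\]
the right-hand side is an integral linear function of $\mu\in P^\vee$. Then
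\eqref{eq:cyc} holds at $z=q^\mu$ by \eqref{eq:spec}, and hence identically, by
Zariski density.

Finally, $\sum_{\bar a=i}\beta_a$ is $\sigma$-invariant, so it pairs to zero
with $\delta^\flat-\delta\in(\sigma-1)\ti Q$. This gives
$\sum_{\bar a=i}\pair{\eta_a}{\mu}=\pair{\alpha_i}{\mu}$.
\end{proof}

\begin{lem}\label{lem:block}
Let $u\in\BT$ be homogeneous, and put
$c=z^{\eta_a}q^{-\ef{\beta_a}{|u|^\flat}}$. For $p\ge0$,
\[
\frac{\phi(y_a^pu)}{(q)_p}=
\begin{cases}
\displaystyle\sum_{k=0}^p\frac{q^{k^2}c^k}{(q)_{p-k}}\,
\frac{\phi(uy_{\sigma a}^k)}{(q)_k}&\text{if }a\in I,\\[5mm]
\displaystyle c^p\,\frac{\phi(uy_{\sigma a}^p)}{(q)_p}&\text{if }a\notin I.
\end{cases}
\]
\end{lem}

\begin{proof}
We have $\ef{\beta_a}{\beta_a^\flat}=[a\in I]$. So the second case follows by
applying \eqref{eq:cyc} $p$ times. In the first case, \eqref{eq:cyc} gives
\[
\phi(y_a^pu)=\phi(y_a^{p-1}u)+cq^p\,\phi(y_a^{p-1}uy_{\sigma a}),
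\]
and replacing $u$ by $uy_{\sigma a}$ replaces $c$ by $cq$. By induction on $p$,
the coefficient of $\phi(uy_{\sigma a}^k)$ in $\phi(y_a^pu)$ is
\[
q^{k^2}c^k\left(\binom{p-1}{k}_{\!q}+q^{p-k}\binom{p-1}{k-1}_{\!q}\right)
=q^{k^2}c^k\binom{p}{k}_{\!q}.\qedhere
\]
\end{proof}

\subsection{Recursion formula for $F$.}

\begin{prop}\label{prop:rec}
We have $\CG(z)F=F$.
\end{prop}

\begin{proof}
For $0\le s\le m$, set
\[
F^{(s)}=\sum_d\frac{\phi\bigl(y_{\sigma^s1}^{d_1}\cdots y_{\sigma^sn}^{d_n}\bigr)}{(q)_d}\,Q^d,
\]
so that $F^{(0)}=F^{(m)}=F$. Use Lemma~\ref{lem:block} to move the $n$ powers to
the right end, one after another, and let $k_i$ be the new exponent of the
$i$-th power. For $a=\sigma^si$ we have $\ef{\beta_a}{\beta_j}=0$ if $j>i$. So
the constant $c$ at the $i$-th step is
$z^{\eta_a}q^{\sum_{j<i}k_j\ef{\beta_a}{\beta_j}}$. Writing
$\hat k=\sum_{i\in I}k_i\beta_i$, we obtain
\[
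F^{(s)}=\Bigl(\prod_{\sigma^si=i}E(Q_i)\Bigr)\Gamma_sF^{(s+1)},\qquad
\Gamma_sQ^k=q^{\ef{\sigma^s\hat k}{\hat k}}\,z^{\sum_ik_i\eta_{\sigma^si}}\,Q^k .
\]
The product in parentheses is $E_\lo E_\sh$ for $s=0$, and $E_\sh$ for $0<s<m$.

Split $\hat k=k'+k''$ into the parts supported on $I_\sh$ and on $I_\lo$. Since
$\sigma k'=k'$,
\[
\ef{\sigma^s\hat k}{\hat k}=\ef{k'}{k'}+(k',k'')+\ef{\sigma^sk''}{k''}
=p_\sh(k)+\ef{\sigma^sk''}{k''}.
\]
Also $\eta_i=\alpha_i$ for $i\in I_\sh$. Hence $\Gamma_s=\Gamma_\sh\Gamma'_s$,
where $\Gamma'_s$ is diagonal and its eigenvalue on $Q^k$ depends only on $k''$.
Such an operator commutes with $E_\sh$ and $\Gamma_\sh$. By \eqref{eq:fold},
$\sum_{s=0}^{m-1}\ef{\sigma^sk''}{k''}=p_\lo(k)$. Moreover,
$\sum_{s=0}^{m-1}\eta_{\sigma^si}=\alpha_i$ for $i\in I_\lo$. Thus
$\Gamma'_0\cdots\Gamma'_{m-1}=\Gamma_\lo$. Composing the $m$ relations gives
$F=E_\lo(E_\sh\Gamma_\sh)^m\Gamma_\lo F$.
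\end{proof}

Let $\iota$ be the linear map with $\iota(\alpha_i^\vee)=\alpha_i$ for
$i\in I_\lo$ and $\iota(\alpha_i^\vee)=m\alpha_i$ for $i\in I_\sh$. It comes from
an invariant form, so $\iota(\alpha^\vee)$ is a positive multiple of $\alpha$
for every root $\alpha$. The operator $\CG(z)$ is triangular with respect to
$\le$, and its diagonal entry at $Q^d$ is
\begin{equation}\label{eq:eps}
\varepsilon_d(z)=q^{mp_\sh(d)+p_\lo(d)}z^{\iota(d)}
=q^{\pair{\iota(d)}{d}/2}\,z^{\iota(d)} .
\end{equation}
Since $\varepsilon_d\ne1$ for $d\ne0$, the equation $\CG(z)K=K$ has a unique
solution with constant term $1$.

\begin{lem}\label{lem:cov}
For $e\in Q^{\vee,+}$, we have
$\CG(z)\circ Q^e=\varepsilon_e(z)\,Q^e\circ\CG(q^ez)$.
\end{lem}

\begin{proof}
For adjacent nodes $i$ and $j$, the integer $\pair{\alpha_i}{\alpha_j^\vee}$ is
$-m$ if $i\in I_\lo$ and $j\in I_\sh$, and is $-1$ otherwise. Define
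$\Theta Q^k=q^{-\sum k_ie_j}Q^k$, the sum being over adjacent $i\in I_\lo$ and
$j\in I_\sh$. Let $c_\bullet$ be the eigenvalue of $\Gamma_\bullet(z)$ on $Q^e$.
Expanding $p_\bullet(k+e)$, we find
\[
\Gamma_\sh(z)\circ Q^e=c_\sh\,Q^e\circ\Gamma_\sh(q^ez)\,\Theta,\qquad
\Gamma_\lo(z)\circ Q^e=c_\lo\,Q^e\circ\Gamma_\lo(q^ez)\,\Theta^{-m}.
\]
The operator $\Theta$ commutes with $E_\sh$ and with the diagonal operators, so
its powers cancel in \eqref{eq:G}. Finally, $c_\sh^mc_\lo=\varepsilon_e(z)$.
\end{proof}

\subsection{Admissibility of $F$.}

\begin{prop}\label{prop:Fadm}
The series $F$ is admissible.
\end{prop}

\begin{proof}
We have $F_0=\phi(1)=1$.

(A) By \eqref{eq:phi}, $\Pi\cdot\phi(t^{-\bp})$ is a monomial times
$\prod_\alpha(q^{p_\alpha+1}z^\alpha;q)_\infty$, which is holomorphic.

(B) Suppose that $\varepsilon_d=1$ identically on $Z_{\alpha,r}$. Then
$\iota(d)=l\alpha$ for some $l\in\BZ$, and so $d=k\alpha^\vee$ for some $k$. By
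\eqref{eq:eps}, $\varepsilon_d=q^{l(k-r)}$ on $Z_{\alpha,r}$. Hence $d=0$ or
$d=r\alpha^\vee$. Now consider, on $Z_{\alpha,r}$, the series
\[
\ti F(z)-\ti F_{r\alpha^\vee}(z)\,Q^{r\alpha^\vee}F(q^{r\alpha^\vee}z),
\]
which is defined by (A). It is fixed by $\CG(z)$, by Proposition~\ref{prop:rec}
and Lemma~\ref{lem:cov}, since $\varepsilon_{r\alpha^\vee}=1$ on $Z_{\alpha,r}$.
Its constant term is $\Pi|_{Z_{\alpha,r}}=0$, and its coefficient of
$Q^{r\alpha^\vee}$ is zero. If it were nonzero, a minimal degree $d$ occurring
in it would satisfy $\varepsilon_d=1$ on $Z_{\alpha,r}$, which is impossible. In
view of \eqref{eq:refl}, this proves (B).

(C) For $G=SL_2$ we have $y_1=t_1^{-1}$ and $\phi(t_1^{-r})=1/(qz_1;q)_r$. So
Proposition~\ref{prop:rec} for $SL_2$ says that
$\sum_rQ_i^r/\bigl((q)_r(qz_i;q)_r\bigr)$ is fixed by the operator
$Q_i^k\mapsto q^{k^2}z_i^kE(Q_i)Q_i^k$. For general $G$, set $Q_j=0$ for
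$j\ne i$. Then $\CG(z)$ becomes this operator or its $m$-th power, and (C)
follows from the uniqueness of the fixed series with constant term $1$.

(D) Let $d\ne0$. The entries of $\CG(z)$ are polynomials in the $z_i$, and
\[
(1-\varepsilon_d)F_d=\sum_{e<d}\CG_{d,e}F_e .
\]
As $s\to0$, all $z_i$ and $\varepsilon_d$ tend to $0$. So $F_d(s^\xi)$ is
bounded, by induction on $d$. Similarly,
\[
(1-\varepsilon_d^{-1})F_d=\sum_{e<d}(\CG^{-1})_{d,e}F_e .
\]
By \eqref{eq:G}, $\CG^{-1}$ is $\Gamma_\lo^{-1}\Gamma_\sh^{-1}$ times an operator
whose entries are polynomials in the $z_i^{-1}$. Hence $(\CG^{-1})_{d,e}$ is
$\prod_iz_i^{-d_i}$ times such a polynomial, and it tends to $0$ as
$s\to\infty$. By induction on $d$, so does $F_d(s^\xi)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: part 3.}\label{sec:prf3}

\subsection{Completion of the proof.}

The series $J$ is admissible by Lemmas~\ref{lem:JAB} and \ref{lem:JCD}, and $F$
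is admissible by Proposition~\ref{prop:Fadm}. Hence $J=F$ by
Proposition~\ref{prop:rigid}, and Theorem~\ref{thm:main} is proved.
Theorem~\ref{ithm1} follows from it by \eqref{eq:spec} and \eqref{eq:mono}.
Theorem~\ref{ithm2} follows from Proposition~\ref{prop:rec} and \eqref{eq:eps}.

\subsection{Proof of Corollary~\ref{icor3}.}

For $\mu=0$ we have $D_\mu=1$ and $\langle1\rangle_\mu=1$. The only component of
$\bE$ that contributes to the coefficient of $Q^d$ in \eqref{eq:mirror} is
$x_1^{d_1}\cdots x_n^{d_n}/(q)_d$. This gives the stated equality. The trace lies
in $\BZ_{\ge0}[q^{\pm1}]$ by Proposition~\ref{prop:feigin}\,(2) and
Lemma~\ref{lem:tr}. It has no negative powers of $q$, because $J_d(q,1)$ is by
definition a power series in $q$.

\subsection{Proof of Corollary~\ref{icor4}.}

The projection $G/B\to G/P_S$ induces a map from the graph space of $G/B$ in
degree $d$ to that of $G/P_S$ in degree $\bar d$. Both coarse spaces are
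irreducible \cite{KP} and have quotient singularities. Since $d$ is the Peterson
lift, the map is surjective with rational general fiber \cite{Wo}. For such a
map, the pushforward of the class of the structure sheaf in equivariant
$K$-theory is the class of the structure sheaf (a consequence of a theorem of
Koll\'ar; see \cite[Theorem~3.1]{BM}).

Let $\lambda\in P$ satisfy $\pair{\lambda}{\alpha_j^\vee}=0$ for $j\in S$. The
corresponding line bundle is pulled back from the second graph space, so the two
Euler characteristics agree. Compute the first by \eqref{eq:graph}, and the
second by the same localization formula for $G/P_S$. As a function of such
$\lambda$, the character $z^{w\lambda}q^{\pair{\lambda}{e}}$ depends exactly on
the coset $wW_S$ and on the image $\bar e$ of $e$. Distinct characters are
linearly independent. Comparing the coefficients of
$z^\lambda q^{\pair{\lambda}{d}}$, we obtain
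\[
\frac{J^S_{\bar d}(q,z)}{\prod_{\alpha\in\Delta^+\setminus\Delta_S^+}(1-z^\alpha)}
=\sum_{w\in W_S}\ \sum_{e\in Q_S^{\vee,+},\ e\le d}A_{w,d-e}.
\]
The denominator on the left is $W_S$-invariant. The corollary now follows from
Theorem~\ref{thm:main}.

\appendix
\section*{Appendix.}
\section{An example in type $B_2$.}\label{sec:ex}

Let $\alpha_1$ be long and $\alpha_2$ short. Then $\ti I=\{1,2,1'\}$ has type
$A_3$, and $\sigma$ exchanges $1$ and $1'$. The word $(1,2,1,2)$ unfolds to
$(1,1',2,1,1',2)$, and
\begin{gather*}
x_1=t_1+t_4,\qquad x_2=t_3+t_6,\\
y_1=t_4^{-1}+t_3^{-1}t_4^{-1}t_6+q^{-1}t_2^{-1}t_3^{-1}t_4^{-1}t_5t_6,\qquad
y_2=t_6^{-1}.
\end{gather*}
Three terms of $x_1x_2\cdot y_1y_2$ have nonzero trace:
\begin{gather*}
t_4t_6\cdot t_4^{-1}t_6^{-1}=q,\qquad t_4t_3\cdot t_3^{-1}t_4^{-1}=1,\\
t_1t_3\cdot q^{-1}t_2^{-1}t_3^{-1}t_4^{-1}t_5=t_1t_2^{-1}t_4^{-1}t_5
=q\,(t_2t_4)^{-1}\sigma(t_2t_4).
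\end{gather*}
The third is not a constant, and is seen only by the twisted trace. For
$d=\alpha_1^\vee+\alpha_2^\vee$, Corollary~\ref{icor3} gives
$J_d(q,1)=(1+2q)/(1-q)^4$.

On the other hand, the recursion of Theorem~\ref{ithm2} in this degree is
\[
(1-qz_1z_2^2)\,J_d=\frac{J_{\alpha_2^\vee}+qz_1(1+z_2)J_{\alpha_1^\vee}}{1-q},
\]
so that
\[
J_d(q,z)=\frac{1+qz_1z_2-q^2z_1z_2-q^2z_1z_2^2}
{(1-q)^2(1-qz_1)(1-qz_2)(1-qz_1z_2^2)} .
\]
At $z=1$ this agrees with the value above.

\end{document}
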